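\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\Sh{\mathfrak{s}}
\newcommand\eps{\varepsilon}

\title{Charlier measures and the limit of the weighted linear sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We regard sieve weights as polynomials on the support of a product of Charlier measures, and study their Christoffel transforms by duality. We prove that there is an absolute constant $\delta_0>0$ with the following property. For each $R\ge2$ and all large $D$, there is a sequence of squarefree integers $n\le D^{R-\delta_0}$, with density $1/d$ and level of distribution $D$, all of whose members have more than $R$ prime factors. This disproves, for every $R\ge 2$, the conjecture $\Lambda_R=R$ on the limit of the weighted linear sieve. In particular, level of distribution $x^{1/2+\eps}$ alone does not guarantee a number with at most two prime factors in a sequence of integers up to $x$.
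\end{abstract}

\section{Introduction}
The weighted linear sieve finds almost primes in a sequence from two pieces of information. The members of the sequence are at most $D^g$, and the proportion of multiples of $d$ is close to $1/d$ (or to another density of dimension one) for $d\le D$. Write $\Lambda_R$ for the supremum of those $g$ for which this information forces, when $D$ is large, a member with at most $R$ prime factors (see \cite[Ch.~5]{G3} and \cite[Ch.~9]{HR}).

Lower bounds for $\Lambda_R$ come from the choice of weights. For all $R\ge2$, Richert \cite{Ri} obtained $\Lambda_R>R-0.262$, Laborde \cite{La} obtained $\Lambda_R>R-0.145$, and Greaves \cite{G1,G2} obtained $\Lambda_R>R-0.125$ together with $\Lambda_2>1.955$. In the other direction, Selberg's parity example gives $\Lambda_R\le R$: take the integers of size $D^{1+\eps}$ with an even number of prime factors, and multiply them by $R-1$ primes slightly larger than $D$. It has been conjectured that this is the only obstruction, so that $\Lambda_R=R$ (for accounts of the problem, see \cite[Ch.~5]{G3} and \cite{MZ}). We know of no earlier improvement of the bound $\Lambda_R\le R$.

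The aim of this paper is to disprove that conjecture.

\begin{theorem}\label{main}
There is an absolute constant $\delta_0>0$ with the following property. Given an integer $R\ge2$ and $A>0$, for all large $D$ there are numbers $a_n\ge0$ with $\sum_na_n=1$, supported on squarefree integers $n\le D^{R-\delta_0}$ with at least $R+1$ prime factors, such that
\begin{equation}\label{level}
\Big|\sum_{d\mid n}a_n-\frac1d\Big|\le\frac1{d(\log D)^A}\qquad\text{for all squarefree }d\le D.
\end{equation}
Hence $\Lambda_R\le R-\delta_0$ for every $R\ge2$.
\end{theorem}

Condition (\ref{level}) is stronger than the usual hypotheses on the remainders, which are only required on average. Multiplying by $D^{R+2}$ and rounding turns the $a_n$ into integer multiplicities. Together with Greaves' bound, the theorem places $R-\Lambda_R$ between two positive absolute constants. Our $\delta_0$ is effective but extremely small, and we do not determine $\Lambda_R$.

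The method has a parallel in Dur\'an's work \cite{Du} on the Charlier measure $\rho_a=\sum_{x\ge0}\frac{a^x}{x!}\delta_x$. There a Christoffel transform (the multiplication of the measure by a polynomial) is read in a dual variable, where each linear factor becomes a first order difference operator. Positivity on the support of the measure then becomes a sign condition on the dual side. A similar principle appears here; no theorem of \cite{Du} and no exceptional polynomial is needed. The duality we use exchanges the values of a polynomial $\theta$ with its coefficients $\hat\theta(j)$ in the basis $\binom xj$, the basis in which the Charlier polynomials $c_n^a$ display their self-duality. If $\deg\theta\le n$, then, in the normalization of \cite{Du},
\begin{equation}\label{charlier}
e^{-a}\int\theta\,d\rho_a=\sum_{j=0}^n\hat\theta(j)\frac{a^j}{j!}=\sum_{x=0}^n\theta(x)\,(-1)^{n-x}c_{n-x}^{-a}(-1)\,\frac{a^x}{x!}.
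\end{equation}
In a sieve problem there is one Charlier measure for each size of prime. The reflected Charlier polynomial in (\ref{charlier}) then becomes Dickman's function.

The paper is organized as follows. In Section 2 we set up this duality for a continuous product of Charlier measures. An integer is replaced by the configuration of the numbers $\log p/\log D$, $p\mid n$.

In Section 3 we introduce admissible weights $\theta$, which would have to exist if Theorem \ref{main} were false for $R=2$. We prove that they almost vanish on the configurations with an even number of points whose sum is just above $1$ (Lemma \ref{tight}).

In Section 4 we show that an admissible weight has size $\gg t$, on average, at a single small point $t$. We then perform a Christoffel transform at such points. The transform moves the vanishing from the even to the odd configurations. The error in this step is a dual coefficient, which the sign of $\theta$ bounds from the side that we need (Lemma \ref{odd}).

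In Section 5 we prove that a nonnegative function cannot be so unbalanced between the two parities unless its mass grows rapidly as smaller points are allowed. Section 4 excludes such growth, so admissible weights do not exist (Theorem \ref{none}).

In Section 6 we return to the integers and prove Theorem \ref{main}.

Besides the parity example, we use two devices that go back to Selberg \cite{Se}: the linear programming duality between sieves and sequences, and the grouping of primes into short intervals (see also \cite{Br}). Sequences built from the sizes of prime factors were used by Ford \cite{Fo} and by Ford and Maynard \cite{FM} to show limitations of sieves which detect primes.

\section{Preliminaries}
Up to Section 6, all implied constants, and the constants denoted by $C$, are absolute. We write $f_+$ and $f_-$ for the positive and negative parts of $f$, and $\gamma$ for Euler's constant.

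\subsection{Configurations and dual functions}
A configuration is a finite multiset $X=\{t_1,\dots,t_N\}$ of positive numbers. We put $N(X)=N$ and $T(X)=t_1+\dots+t_N$. Unions add multiplicities, and a sum over $U\subseteq X$ has $2^N$ terms.

Let $\Omega_w$ be the set of configurations, the empty one included, all of whose points are at least $w$. Let $\Omega_w^+$ and $\Omega_w^-$ be its parts with $N$ even and $N$ odd. Writing an interval $J$ after any of these sets, as in $\Omega_w^-(J)$, adds the condition $T\in J$. We use the measure
$$
\int F\,d\nu=F(\emptyset)+\sum_{N\ge1}\frac1{N!}\int F(t_1,\dots,t_N)\frac{dt_1}{t_1}\cdots\frac{dt_N}{t_N}.
$$
It factorizes over disjoint intervals, and on an interval $I$ the number of points is distributed as $\rho_a$ with $a=\int_Idt/t$. The definition gives
\begin{equation}\label{split}
\int\sum_{U\subseteq X}F(U,X\setminus U)\,d\nu(X)=\iint F(U,V)\,d\nu(U)\,d\nu(V).
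\end{equation}
The dual $\hat f$ of a real function $f$ of configurations is defined by either of the equivalent formulas
\begin{equation}\label{dual}
\hat f(S)=\sum_{U\subseteq S}(-1)^{N(S)-N(U)}f(U),\qquad f(X)=\sum_{S\subseteq X}\hat f(S).
\end{equation}
We say that $f$ has \emph{level one} if $\hat f$ is bounded and measurable, and $\hat f(S)=0$ whenever $T(S)>1$. For such a function, defined at least on $\Omega_w$, we put
$$
\|f\|_w=\int_{\Omega_w([0,1])}(|f|+|\hat f|)\,d\nu,\qquad E_f(w)=\frac{e^{-\gamma}}w\int_{\Omega_w}\hat f\,d\nu .
$$

\subsection{Dickman and Buchstab functions}
Dickman's function is the continuous function with $\varrho=1$ on $[0,1]$ and $u\varrho'(u)=-\varrho(u-1)$ for $u>1$. Buchstab's function is the continuous function on $[1,\infty)$ with $\omega(u)=1/u$ on $[1,2]$ and $(u\omega(u))'=\omega(u-1)$ for $u>2$. We put $\alpha(u)=\varrho(u-1)/u$ for $u\ge1$, and $\alpha(u)=\omega(u)=0$ for $u<1$. Thus $\alpha=-\varrho'$.

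The following facts are classical (see \cite[Ch.~III.5 and III.6]{Te}). The function $\varrho$ is positive and nonincreasing, $\int_0^\infty\varrho=e^\gamma$, and $u\varrho(u)=\int_{u-1}^u\varrho$ for $u\ge1$. Moreover $0\le\alpha,\omega\le1$, and
\begin{align}
\varrho(u)+\alpha(u)+|\omega(u)-e^{-\gamma}|&\ll e^{-u},&&u\ge0,\label{decay}\\
|\alpha'(u)|+|\omega'(u)|&\ll u\varrho(u),&&u>1,\ u\ne2.\label{deriv}
\end{align}
The expansions of $\varrho$ and $\omega$ in iterated integrals read
\begin{equation}\label{iter}
\int_{\Omega_w([0,v])}(-1)^Nd\nu=\varrho(v/w),\qquad \nu\big(\Omega_w([0,v])\big)=1+\int_0^{v/w}\omega(u)\,du.
\end{equation}
Hence, on the nonempty configurations of $\Omega_w^\pm$, the sum $T$ has density $(\omega\mp\alpha)(v/w)/(2w)$ at $v$.

For a function $f$ of level one we define
\begin{equation}\label{defm}
m_f^\pm(w,y)=\frac1{2w}\int_{\Omega_w}f(X)\,\big(\alpha\mp(-1)^{N(X)}\omega\big)\Big(\frac{y-T(X)}w\Big)d\nu(X).
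\end{equation}

\begin{lemma}\label{dens}
Let $f$ have level one. For every bounded interval $J$,
\begin{equation}\label{d1}
\int_{\Omega_w^\pm(J)}(f-\hat f)\,d\nu=\int_Jm_f^\pm(w,y)\,dy.
\end{equation}
For almost every $y>1$,
\begin{equation}\label{d2}
m_f^\pm(w,y)=\tfrac12E_f(w)+O\big(w^{-1}e^{-(y-1)/w}\|f\|_w\big).
\end{equation}
Finally,
\begin{equation}\label{d3}
E_f(w)=\frac{e^{-\gamma}}w\int_{\Omega_w([0,1])}f(X)\,\varrho\Big(\frac{1-T(X)}w\Big)d\nu(X).
\end{equation}
\end{lemma}

\begin{proof}
For $Y\in\Omega_w^\pm$, the first formula in (\ref{dual}) gives
$f(Y)-\hat f(Y)=\mp\sum_{X\subsetneq Y}(-1)^{N(X)}f(X)$.
Apply (\ref{split}) and integrate first over the nonempty configuration $Y\setminus X$. This gives (\ref{d1}).

If $T(Y)>1$, then $f(Y)-\hat f(Y)=\sum_{S\subsetneq Y}\hat f(S)$. The same computation shows that, for almost every $y>1$,
$$
m_f^\pm(w,y)=\frac1{2w}\int_{\Omega_w}\hat f(S)\big(\omega\mp(-1)^{N(S)}\alpha\big)\Big(\frac{y-T(S)}w\Big)d\nu(S).
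$$
Now (\ref{d2}) follows from (\ref{decay}).

For (\ref{d3}), integrate the first formula in (\ref{dual}) over $\Omega_w([0,1])$ and use (\ref{split}) and (\ref{iter}).
\end{proof}

Formula (\ref{d3}) is the analogue of (\ref{charlier}). By (\ref{d1}), for $y>1$ the function $m_f^\pm(w,y)$ is the density in $T$ of the measure $f\,d\nu$ on $\Omega_w^\pm$.

\subsection{Christoffel transform}
Put $\Sh_Zf(X)=f(Z\cup X)$ and $\Sh_t=\Sh_{\{t\}}$. Let $N_I(X)$ be the number of points of $X$ in an interval $I$. By (\ref{split}), the Christoffel transform $N_I\,d\nu$ satisfies
\begin{equation}\label{chr}
\int F\,N_I\,d\nu=\int_I\Big(\int\Sh_tF\,d\nu\Big)\frac{dt}t .
\end{equation}
On the dual side, $\Sh_t$ is the first order difference operator $\hat f\mapsto\hat f+\Sh_t\hat f$. In general, (\ref{dual}) gives $\widehat{\Sh_Zf}(S)=\sum_{Z'\subseteq Z}\hat f(S\cup Z')$. Hence, if $f$ has level one, so has $\Sh_Zf$, and $\Sh_sf=f$ for $s>1$. Moreover,
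\begin{equation}\label{edge}
\hat f(S)=\widehat{\Sh_Zf}(S)=\sum_{U\subseteq S}(-1)^{N(S)-N(U)}f(U\cup Z)\quad\text{if }T(S)+\min Z>1.
\end{equation}

\begin{lemma}\label{apriori}
Let $W_0=[1.05,1.95]$. If $f$ has level one and $w\le0.01$, then
$$\|f\|_w\ll w^{-4}\int_{\Omega_w(W_0)}|f|\,d\nu.$$
\end{lemma}

\begin{proof}
Call the last integral $\mathcal I$. All integrals below are over subsets of $\Omega_w([0,2])$. By (\ref{split}) and (\ref{iter}), summing a nonnegative function over subconfigurations multiplies its integral by $O(1/w)$. By (\ref{chr}), adjoining a point and averaging it over a fixed subinterval of $[0.4,2]$ costs a factor $O(1)$.

If $T(X)\le0.85$, use $f(X)=f(X\cup\{s\})$ with $s\in[1.05,1.1]$. On $\{T\le0.85\}$ the integral of $|f|$ is then $O(\mathcal I)$, and that of $|\hat f|$ is $O(\mathcal I/w)$.

Suppose next that $T(S)\le1$ and that $S$ has a point $\ge0.8$. Use (\ref{edge}) with $Z=\{s\}$, $s\in[0.4,0.5]$. Each $U\cup Z$ has $T\le0.7$ or $T\in[1.2,1.5]$. So the integral of $|\hat f|$ over these $S$ is $O(\mathcal I/w)$. By (\ref{dual}), the integral of $|f|$ over the configurations with a point $\ge0.8$ and $T\le1.05$ is $O(\mathcal I/w^2)$.

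Finally, if $0.85<T(S)\le1$, use (\ref{edge}) with $Z=\{s\}$, $s\in[0.8,0.9]$. Each $U\cup Z$ is of the kind just treated or has $T\in W_0$. Hence $\int|\hat f|\,d\nu\ll\mathcal I/w^3$, and (\ref{dual}) completes the proof.
\end{proof}

\section{Admissible weights}
From now on $W=[1.01,1.99]$ and $0<\delta<10^{-3}$.

\begin{definition}
A function $\theta$ of level one on $\Omega_\delta$ is a \emph{$\delta$-admissible weight} if
\begin{align}
&\theta(X)\le0\quad\text{whenever }N(X)\ge3\text{ and }T(X)\le2-\delta,\label{A1}\\
&\int_{\Omega_\delta^-(W)}\theta\,d\nu>0.\label{A2}
\end{align}
\end{definition}

Throughout Sections 3--5, $\theta$ is a $\delta$-admissible weight. Only single points can contribute positively to (\ref{A2}), and there $\theta(t)=\theta(\emptyset)$. So $\theta(\emptyset)>0$, and we normalize $\theta(\emptyset)=1$. Then
\begin{equation}\label{oddW}
\int_{\Omega_\delta^-(W)}|\theta|\,d\nu\le2,\qquad \int_{\Omega_w^-(W)}\theta\,d\nu>0\quad(\delta\le w\le1).
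\end{equation}
Put $k(t)=\theta(\{t\})$ and $h(x)=1-k(1-x)$. Thus $k(t)=1$ for $t>1$, and $h(x)=0$ for $x<0$. Since $\theta$ has level one,
\begin{align}
\theta(t_1,t_2)&=k(t_1)+k(t_2)-1=k(t_1)-h(1-t_2)&&\text{if }t_1+t_2>1,\label{pair}\\
\theta(t_1,t_2,1-x)&=\theta(t_1,t_2)-h(x)&&\text{if }x<\min(t_1,t_2).\label{triple}
\end{align}
From (\ref{A1}) and (\ref{triple}) we get
\begin{equation}\label{hlow}
\theta(t_1,t_2)\le h(x)\quad\text{if }x<\min(t_1,t_2)\text{ and }t_1+t_2\le1+x-\delta.
\end{equation}
Taking $t_2=1-x$ gives
\begin{equation}\label{sub}
k(t)\le2h(x)\quad\text{if }x<1/2\text{ and }x<t\le2x-\delta.
\end{equation}

\begin{lemma}\label{single}
We have $\int_\delta^1|k(t)|\,dt/t\ll1$, and $h(x)\ge-C$ for $0<x\le0.45$.
\end{lemma}

\begin{proof}
By (\ref{oddW}), $|\theta|$ has integral $O(1)$ over the triples with $T\in W$. Adjoining a point of $(1,1.01]$, we see that the same holds over the pairs with $T\in[0.5,0.98]$. We now integrate the following identities over $t$, $t_1$ and $t_2$, in the order given.
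\begin{itemize}
\item For $t\le0.45$ and $t_1,t_2\in[0.51,0.53]$: $k(t)=\theta(t,t_1)+\theta(t,t_2)-\theta(t,t_1,t_2)$.
\item For $0.55\le t\le1$ and $t_1,t_2\in[0.46,0.49]$: $k(t)=1+\theta(t,t_1,t_2)-\theta(t_1,t_2)$.
\item For $0.45\le t\le0.55$ and $t_1,t_2\in[0.6,0.7]$: $k(t)=2+\theta(t,t_1,t_2)-k(t_1)-k(t_2)$.
\end{itemize}
This proves the first claim. For the second, average (\ref{hlow}) over $t_1,t_2\in[0.46,0.49]$.
\end{proof}

\begin{lemma}\label{norm}
There is an absolute $w_*>0$ such that, for $\delta\le w\le w_*$,
\begin{equation}\label{Elow}
\|\theta\|_w\ll w^{-5},\qquad E_\theta(w)\ge-Cw^{-5}e^{-0.01/w}.
\end{equation}
Consequently, for almost every $y\in(1,1.01]$,
\begin{equation}\label{mlow}
m_\theta^+(w,y)\ge-Cw^{-6}e^{-(y-1)/w}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{d1}) and (\ref{d2}), the integrals of $\theta$ over $\Omega_w^+(W)$ and over $\Omega_w^-(W)$ both equal $0.49E_\theta(w)+O(e^{-0.01/w}\|\theta\|_w)$. The second is positive. So the first, and also $E_\theta(w)$, is at least $-Ce^{-0.01/w}\|\theta\|_w$.

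In $\Omega_w^+(W)$ only pairs can have $\theta>0$. By (\ref{pair}) and Lemma \ref{single}, the integral of $|\theta|$ over them is $O(\log(1/w))$. Hence
$$\int_{\Omega_w(W)}|\theta|\,d\nu\ll\log(1/w)+e^{-0.01/w}\|\theta\|_w.$$
For small $w$, Lemma \ref{apriori} now gives $\|\theta\|_w\ll w^{-5}$. This proves (\ref{Elow}), and (\ref{mlow}) follows from (\ref{d2}).
\end{proof}

Let $1+w<y\le1.01$. The contribution of the pairs to the density $m_\theta^+(w,y)$ is
$$P(w,y)=\int_w^{y/2}\frac{k(t)+k(y-t)-1}{t(y-t)}\,dt.$$
By (\ref{A1}), $m_\theta^+(w,y)\le P(w,y)$ for almost every such $y$. For any $c\in[1/2,y/2]$, a change of variable gives
\begin{equation}\label{P}
P(w,y)=\int_w^c\frac{k(t)\,dt}{t(y-t)}-\int_0^{1-c}\frac{h(x)\,dx}{(1-x)(y-1+x)}+\int_c^{y/2}\frac{dt}{t(y-t)}.
\end{equation}
The last term is $O(y-1)$.

\begin{lemma}\label{tight}
Let $\xi>0$ be small enough, and let $\delta$ be small enough in terms of $\xi$. Then there is $\eps\in[\delta,\xi]$ such that
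$$\int_{\Omega_\xi^+([1+\eps,1+2\eps])}|\theta|\,d\nu\ll\xi\eps.$$
\end{lemma}

\begin{proof}
By (\ref{mlow}), $P(\delta,y)\ge-1$ for some $y\in[1+\sqrt\delta,1+2\sqrt\delta]$. By Lemma \ref{single}, the second integral in (\ref{P}), with $c=1/2$, is therefore bounded above.

The contribution of $h_-$ to that integral is $O(1)$. Indeed, $h_-\ll1$ on $(0,\sqrt\delta]$, and for $\sqrt\delta\le x<1/2$ inequality (\ref{sub}) gives $h_-(x)\le x^{-1}\int_x^{3x/2}|k|$. It follows that
$$\int_{\sqrt\delta}^{1/2}(|k(t)|+|h(t)|)\frac{dt}t\ll1.$$
Apply the pigeonhole principle to the numbers $v=\xi^{4^j}$, $0\le j\le C/\xi$. If $\delta$ is small enough, we find $v\le\xi$ with $v^4\ge\sqrt\delta$ and
$$\int_{v^4}^v(|k(t)|+|h(t)|)\frac{dt}t\le\xi.$$
Put $w=v^4$, $\eps=v^3$ and $J=[1+\eps,1+2\eps]$. Choose $x_0\in(v^2,v)$ with $|h(x_0)|\le\xi/\log(1/v)$.

We bound the integral of $\theta_+$ over $\Omega_w^+(J)$. Only pairs $t\le t'$ contribute. If $t\ge v$, then (\ref{hlow}) gives $\theta(t,t')\le h(x_0)$. These pairs have measure $O(\eps\log(1/v))$, so they contribute $O(\xi\eps)$. By (\ref{pair}), the pairs with $t<v$ contribute
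$$\ll\eps\int_w^v|k(t)|\frac{dt}t+\int_0^vh_-(x)\frac{\eps\,dx}{x+\eps}\ll\xi\eps+w\ll\xi\eps,$$
where we used $h_-\ll1$ on $(0,w]$.

On the other hand, (\ref{mlow}) gives $\int_{\Omega_w^+(J)}\theta\,d\nu\ge-C\eps v^{-24}e^{-1/v}\ge-\xi\eps$. The lemma follows from $|\theta|=2\theta_+-\theta$ and $\Omega_\xi\subseteq\Omega_w$.
\end{proof}

\section{Transforming an admissible weight at small points}
Let $\tau=2^{-j}/3$ with $j$ large, and put $L=\log(1/\tau)$. Assume that $\delta$ is so small that Lemma \ref{tight} applies with $\xi=\tau^{10}$, and take $\eps$ from that lemma. Restricting it to pairs, we find $\beta\in[\eps,2\eps]$ such that
\begin{equation}\label{r}
r(t):=|\theta(t,1+\beta-t)|=|k(t)-h(t-\beta)|\quad\text{satisfies}\quad\int_\tau^{1-\tau}r(t)\,dt\ll\tau^{10}.
\end{equation}
Averaging (\ref{hlow}) over $t_1\in[0.45,0.5]$, with $t_2=1+\beta-t_1$, gives
\begin{equation}\label{hpos}
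h(x)\ge-C\tau^{10}\qquad(3\eps\le x\le0.4).
\end{equation}
We put
$$\tau'=\tau+3\beta,\qquad I=[\tau',\tau'+\tau]\subset[\tau,3\tau],\qquad\kappa=\frac1\tau\int_Ik(t)\,dt.$$

\begin{lemma}\label{kappa}
We have $\kappa\gg\tau$, and $\int_{\tau'}^y|k(t)|\,dt\ll y^2\kappa/\tau$ for $\tau'\le y\le1$.
\end{lemma}

\begin{proof}
Let $\tau\le t\le1/3$. Since $\delta\le\beta$, (\ref{sub}) and (\ref{r}) give
$$k(2t+3\beta)\le2h(t+2\beta)\le2k(t+3\beta)+2r(t+3\beta).$$
So $B(y)=\int_y^{2y}k_+(t+3\beta)\,dt$ satisfies $B(2y)\le4B(y)+O(\tau^{10})$ for $\tau\le y\le1/6$. Iterating,
$$B(y)\le(y/\tau)^2\big(B(\tau)+O(\tau^{10})\big),\qquad y=\tau,2\tau,4\tau,\dots,1/3.$$
Integrating $k(t)+k(1+\beta-t)\ge1-r(t)$ over $[0.4,0.6]$ shows that $B(1/3)\gg1$. Hence $B(\tau)\gg\tau^2$.

By (\ref{r}) and (\ref{hpos}), $\int_\tau^{0.4}k_-\ll\tau^{10}$. Therefore $\kappa\tau=B(\tau)+O(\tau^{10})$, which proves the first claim. Summing over dyadic intervals proves the second for $y\le0.4$. For $y>0.4$ it follows from Lemma \ref{single}.
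\end{proof}

\begin{lemma}\label{mass}
We have
\begin{equation}\label{mass1}
\int_{\Omega_{\tau'}(W)\setminus\Omega_{8\tau}}|\theta|\,d\nu\ll\kappa L^3.
\end{equation}
Moreover, for $\tau^{1/2}\le w\le0.01$ and $\mathcal Z_w=\Omega_{\tau'}([0,w))\setminus\Omega_{8\tau}$,
\begin{equation}\label{mass2}
\int_{\mathcal Z_w}\|\Sh_Z\theta\|_w\,d\nu(Z)\ll w^{-4}\kappa L^3.
\end{equation}
\end{lemma}

\begin{proof}
We first bound $E_\theta(8\tau)$ from above. By (\ref{d2}) and (\ref{Elow}), for some $y=1+\beta'$ with $\tau L^2\le\beta'\le2\tau L^2$ we have
$$\tfrac12E_\theta(8\tau)\le P(8\tau,y)+O(\tau^{10}).$$
Use (\ref{P}) with $c=(1+\beta)/2$. By Lemma \ref{single} and (\ref{hpos}), the range $x<8\tau-\beta$ contributes at least $-C\tau^9$ to its second integral. In the remaining range, substitute $t=x+\beta$ and replace $h(x)$ by $k(t)$. By (\ref{r}), the error is $O(\tau^9)$. Thus
$$
P(8\tau,y)\le\int_{8\tau}^ck(t)\Big[\frac1{t(1+\beta'-t)}-\frac1{(1+\beta-t)(t+\beta'-\beta)}\Big]dt+O(\beta').
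$$
The bracket is $O(\beta'/t^2)$. By Lemma \ref{kappa}, the right side is $O(\beta'L\kappa/\tau)$. Hence $E_\theta(8\tau)\le C\kappa L^3$.

By (\ref{d2}) and (\ref{Elow}), the integral of $\theta$ over the set in (\ref{mass1}) is
$$0.98\big(E_\theta(\tau')-E_\theta(8\tau)\big)+O(\tau^{10})\ge-C\kappa L^3.$$
On this set, $\theta$ can be positive only at pairs $\{t,t'\}$ with $\tau'\le t<8\tau$ and $t'>1$, where it equals $k(t)$. By Lemma \ref{kappa}, the integral of $\theta_+$ is $O(\kappa)$. This proves (\ref{mass1}).

The points of $Z\in\mathcal Z_w$ are smaller than $w$. So $(Z,X)\mapsto Z\cup X$ maps $\mathcal Z_w\times\Omega_w(W_0)$ injectively into the set in (\ref{mass1}), and it preserves the measure. Now (\ref{mass2}) follows by applying Lemma \ref{apriori} to each $\Sh_Z\theta$.
\end{proof}

We now define the transformed function
$$\psi=-\frac1{\kappa\tau}\int_I\Sh_t\theta\,dt.$$
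It has level one, and $\psi(\emptyset)=-1$.

\begin{lemma}\label{psi}
The function $\psi$ has the following properties.
\begin{enumerate}
\item $\psi(X)\ge0$ if $N(X)\ge2$ and $T(X)\le1.9$, and also if $X=\{s\}$ with $s\le1-4\tau$.
\item $\|\psi\|_w\ll w^{-4}L^3$ and $|E_\psi(w)|\ll L^3$ for $\tau^{1/2}\le w\le0.01$.
\item $\psi(\{s\})\ge-CL^3$ for $1-4\tau<s\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from (\ref{A1}). For a single point we first write $\theta(t,s)=\theta(t,s,1+\tau/2)$.

Taking $Z=\{t\}$, $t\in I$, in (\ref{mass2}) gives the bound for $\|\psi\|_w$. In the same way (\ref{mass1}) gives $\int_{\Omega_w(W_0)}|\psi|\,d\nu\ll L^3$. The bound for $E_\psi(w)$ follows by integrating (\ref{d2}) over $W_0$.

For part 3, average the inequality $0\le\psi(s,z)=\psi(s)+\psi(z)+1$ over $z\in[0.4,0.5]$, and use part 2 with $w=0.01$.
\end{proof}

The next lemma transfers Lemma \ref{tight} to $\psi$. Put $w_1=\tau^{1/20}$.

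\begin{lemma}\label{odd}
There is a function $\sigma\ge0$ such that
$$m_\psi^-(w,1)\le-1+\sigma(w)\quad(w_1\le w\le0.01),\qquad\int_{w_1}^{0.01}\sigma(w)\frac{dw}w\ll\tau^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\mathcal Y_w$ be the set of $Y\in\Omega_w([1-3\tau,1])$ with $N(Y)\ge3$. We first prove that
\begin{equation}\label{kink}
\int_{\mathcal Y_w}(\hat\theta)_+\,d\nu\ll\tau^2w^{-6}\kappa L^3.
\end{equation}
Take $Y\in\mathcal Y_w$ and $Z\in\mathcal Z_w\cap\Omega_{4\tau}$. Then (\ref{edge}) applies, and its term $\theta(Y\cup Z)$ is nonpositive by (\ref{A1}). Hence
$$(\hat\theta)_+(Y)\le\sum_{U\subsetneq Y}|\theta(U\cup Z)|.$$
Integrate over $Y$ using (\ref{split}). For fixed $U$, the sum $T(Y\setminus U)$ lies in an interval of length $3\tau$ and has density at most $1/w$. So the left side of (\ref{kink}) is at most $(3\tau/w)\|\Sh_Z\theta\|_w$. By (\ref{decay}) and (\ref{iter}),
$$\nu(\mathcal Z_w\cap\Omega_{4\tau})=e^{-\gamma}\frac w{8\tau}+O(1)\gg\frac w\tau.$$
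Averaging over $Z$ and using (\ref{mass2}) gives (\ref{kink}).

For $t\in I$ put $J_t=[1+\eps-t,1+2\eps-t]\subset[1-3\tau,1]$. If $T(Y)\in J_t$, then $\widehat{\Sh_t\theta}(Y)=\hat\theta(Y)$ by (\ref{edge}). Therefore (\ref{d1}) gives
\begin{align*}
\Sigma(w)&:=\frac1{\kappa\tau\eps}\int_I\int_{J_t}m_{\Sh_t\theta}^-(w,y)\,dy\,dt\\
&=\frac1{\kappa\tau\eps}\int_I\int_{\Omega_w^-(J_t)}\big(\theta(Y\cup\{t\})-\hat\theta(Y)\big)\,d\nu(Y)\,dt.
\end{align*}
When $Y$ is a single point, the integrand equals $k(t)$. By Lemma \ref{kappa}, these $Y$ contribute $1+O(\tau)$. When $N(Y)\ge3$, the term $\theta(Y\cup\{t\})$ contributes $O(\xi/\kappa)=O(\tau^9)$ by Lemma \ref{tight}. For fixed $Y$, the set of $t$ with $T(Y)\in J_t$ has length at most $\eps$. So, by (\ref{kink}), the term $-\hat\theta(Y)$ contributes at least $-C\tau w^{-6}L^3$. Thus
\begin{equation}\label{Sigma}
\Sigma(w)\ge1-C\tau w^{-6}L^3.
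\end{equation}

It remains to replace $y$ by $1$. The functions $\alpha$ and $\omega$ are Lipschitz apart from their jump at $1$. For $1-3\tau\le y\le1$ and $f$ of level one, (\ref{defm}) therefore gives
$$
|m_f^-(w,y)-m_f^-(w,1)|\ll\frac1w\int_{\Omega_{w_1}([0,1])}|f|\Big(\frac\tau w+\mathbf 1_{\{w\le1-T\le w+3\tau\}}\Big)d\nu.
$$
The integral of the right side against $dw/w$ over $[w_1,0.01]$ is $O(\tau w_1^{-2}\|f\|_{w_1})$. Take $f=\Sh_t\theta$, average over $y$ and $t$, and use (\ref{mass2}). We get
$$\int_{w_1}^{0.01}|\Sigma(w)+m_\psi^-(w,1)|\frac{dw}w\ll\tau w_1^{-6}L^3\ll\tau^{1/2}.$$
Together with (\ref{Sigma}), this proves the lemma.
\end{proof}

\section{Nonexistence of admissible weights}
We keep the notation of Section 4. Terms $o(1)$ tend to zero with $\tau$, uniformly in $\theta$, $\delta$ and $w$. For $\tau^{1/2}\le w\le0.01$, write $u=(1-T(X))/w$ and put
$$
G(w)=\frac{e^{-\gamma}}w\int_{\Omega_w([0,1])}\psi_+(X)\varrho(u)\,d\nu,\qquad
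M(w)=\frac1w\int_{\Omega_w([0,1])}\psi_+(X)\alpha(u)\,d\nu.
$$
By (\ref{d3}) and Lemma \ref{psi},
\begin{equation}\label{G}
E_\psi(w)\le G(w),\qquad0\le G(w)\ll L^3.
\end{equation}
Let $\eta=L^{-1/2}$ and $K=L^6$, and define
$$\langle F\rangle=\eta\int_{w_1}^{0.01}F(w)w^{\eta-1}\,dw.$$
Then $\langle1\rangle=1+o(1)$, $K^\eta=1+o(1)$ and $w_1^\eta L^3=o(1)$.

We compare $M$ and $G$ in two ways. The first uses only the kernels $\alpha$ and $\varrho$.

\begin{lemma}\label{harnack}
We have $\langle M\rangle\ge(1-2\eta)\langle G\rangle-o(1)$.
\end{lemma}

\begin{proof}
Put $p(u)=\varrho(u)-e^{-\gamma}\int_u^\infty\varrho$. For $u\le1$ we have $p(u)=e^{-\gamma}u$. For $u\ge1$, the identity $u\varrho(u)=\int_{u-1}^u\varrho$ gives $\varrho(u)\le\alpha(u)$, so $\int_u^\infty\varrho\le\varrho(u)$. In both cases $0\le p(u)\le u\varrho(u)$.

Fix $X\in\Omega_{w_1}$ with $v=1-T(X)>0$, and put $H(w)=p(v/w)/v$. Then
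$$0\le H(w)\le\frac{\varrho(u)}w,\qquad wH'(w)=\frac{\alpha(u)-e^{-\gamma}\varrho(u)}w.$$
The values $w\in[w_1,0.01]$ with $X\in\Omega_w$ form an interval $[w_1,b]$. Integrating by parts and dropping the nonnegative term at $b$,
$$
\int_{w_1}^b\frac{\alpha(u)-e^{-\gamma}\varrho(u)}w\,w^{\eta-1}dw\ge-w_1^\eta\frac{\varrho(v/w_1)}{w_1}-\eta\int_{w_1}^b\frac{\varrho(u)}w\,w^{\eta-1}dw.
$$
Integrate this against $\eta\,\psi_+(X)\,d\nu(X)$. We obtain
$$\langle M\rangle-\langle G\rangle\ge-e^\gamma\eta\big(w_1^\eta G(w_1)+\langle G\rangle\big).$$
Since $e^\gamma<2$, the lemma follows from (\ref{G}).
\end{proof}

The second comparison uses parity.

\begin{lemma}\label{half}
For $w_1\le w\le0.01$,
$$M(w)\le\tfrac12G(w/K^2)-\tfrac34+\sigma(w)+o(1).$$
\end{lemma}

\begin{proof}
Let $1\le y\le1+2w/K$. Only configurations with $T\le y-w\le1-w/2$ contribute to $m_\psi^\pm(w,y)$ in (\ref{defm}). By Lemma \ref{psi}, $\psi\ge0$ on all of them except $\emptyset$. In particular,
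\begin{equation}\label{M}
M(w)=m_\psi^+(w,1)+m_\psi^-(w,1)+w^{-1}\alpha(1/w).
\end{equation}
The last term equals $\varrho(1/w-1)$, which is less than $1/4$.

The kernel $\alpha-(-1)^N\omega$ has a nonnegative jump at $1$. For $X=\emptyset$ its argument is at least $100$, so the jump is not met. As $y$ increases, the jump can therefore only increase $m_\psi^+(w,y)$. Hence (\ref{deriv}) gives
$$
m_\psi^+(w,1)\le m_\psi^+(w,y)+\frac C{Kw}\int_{\Omega_w([0,1-w/2])}|\psi|\,(1+u)\varrho(u)\,d\nu.
$$
In the last term, the part with $u\le L^2$ is $O(L^2(G(w)+1)/K)=O(1/L)$. The part with $u>L^2$ is $O(w^{-2}e^{-L^2}\|\psi\|_w)=o(1)$.

Now put $w'=w/K^2$, so that $w'\ge\tau^{1/2}$, and let $y\ge1+w/K$. We have $\Omega_w^+\subseteq\Omega_{w'}^+$, and $\psi\ge0$ on the even configurations with sum $y$. By (\ref{d1}), (\ref{d2}), Lemma \ref{psi} and (\ref{G}), for almost every such $y$,
$$
m_\psi^+(w,y)\le m_\psi^+(w',y)=\tfrac12E_\psi(w')+O\big(\tau^{-3}L^3e^{-K}\big)\le\tfrac12G(w')+o(1).
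$$
Insert these bounds and Lemma \ref{odd} into (\ref{M}).
\end{proof}

\begin{theorem}\label{none}
If $\delta>0$ is small enough, there is no $\delta$-admissible weight.
\end{theorem}

\begin{proof}
A change of variable and (\ref{G}) give
$$\langle G(\cdot/K^2)\rangle\le K^{2\eta}\big(\langle G\rangle+O(w_1^\eta L^3)\big).$$
By Lemma \ref{odd}, $\langle\sigma\rangle=o(1)$. Lemmas \ref{harnack} and \ref{half} then imply
$$\big(1-2\eta-\tfrac12K^{2\eta}\big)\langle G\rangle\le-\tfrac34+o(1).$$
For a sufficiently small absolute value of $\tau$, the left side is nonnegative and the right side is negative. The only assumption on $\delta$ was that it be small in terms of $\tau$. This proves the theorem.
\end{proof}

\section{Constructing sequences without almost primes}
Fix $\delta$ as in Theorem \ref{none}, and put $Q=2D$. Implied constants may now depend on $\delta$ and on the exponents $A$ and $A'$. We write $\mu$ and $\varphi$ for the functions of M\"obius and Euler. The following standard lemma is Selberg's parity example for squarefree numbers.

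\begin{lemma}\label{pnt}
Let $A'>0$, let $d\le D$ be squarefree, and let $Q^{1.005}\le x_1\le x_2\le Q^2$. Then
$$
d\sum_{\substack{x_1<n\le x_2\\d\mid n}}\frac{\mu^2(n)}{\varphi(n)}=\log\frac{x_2}{x_1}+O\big((\log D)^{-A'}\big),\qquad
d\sum_{\substack{x_1<n\le x_2\\d\mid n}}\frac{\mu(n)}{\varphi(n)}\ll(\log D)^{-A'}.
$$
\end{lemma}

\begin{proof}
Write $n=dm$ with $(m,d)=1$, so that $m>D^{0.005}$. Consider the functions $\mu^2(m)m/\varphi(m)$ and $\mu(m)m/\varphi(m)$, restricted to $(m,d)=1$. Write them as Dirichlet convolutions $1*g_1$ and $\mu*g_2$. The Euler products show that
$$
\sum_l\frac{g_1(l)}l=\frac{\varphi(d)}d,\qquad\sum_l\frac{|g_i(l)|}l\ll\log D,\qquad\sum_l\frac{|g_i(l)|}{l^{2/3}}\ll\prod_{p\mid d}(1-p^{-2/3})^{-1}=D^{o(1)}.
$$
The terms with $l>D^{0.002}$ thus contribute at most a negative power of $D$. For the other terms use $\sum_{j\le x}1/j=\log x+\gamma+O(1/x)$, and the prime number theorem in the form $\sum_{j\le x}\mu(j)/j\ll(\log x)^{-A'-2}$.
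\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with $R=2$. Put $\zeta=(\log D)^{-A-1}$. Let $\mathcal N$ be the set of squarefree $n\le D^{2-\delta/2}$ with at least three prime factors. It suffices to find $a_n\ge0$, $n\in\mathcal N$, with $|\sum_{d\mid n}a_n-1/d|\le\zeta/d$ for all squarefree $d\le D$. Dividing by $\sum_na_n$ then gives (\ref{level}).

Suppose that there are no such numbers. Then the finitely generated cone of vectors $(\sum_{d\mid n}a_n)_d$ misses a compact box, and a hyperplane separates them. So there are real numbers $\lambda_d$, supported on squarefree $d\le D$, such that
$$
\vartheta(n):=\sum_{d\mid n}\lambda_d\le0\quad(n\in\mathcal N),\qquad\sum_d\frac{|\lambda_d|}d=1,\qquad\sum_d\frac{\lambda_d}d>\zeta.
$$
By Lemma \ref{pnt}, for large $D$,
\begin{equation}\label{posit}
\sum_{\substack{Q^{1.01}<n\le Q^{1.99}\\\mu(n)=-1}}\frac{\vartheta(n)}{\varphi(n)}=0.49\,(\log Q)\sum_d\frac{\lambda_d}d+o(\zeta)\ge\zeta.
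\end{equation}
If an integer in this sum has a prime factor below $Q^\delta$, it belongs to $\mathcal N$. So the lower bound remains true when those integers are removed.

Put $\Delta=\zeta/(\log Q)^2$, and divide $[Q^\delta,\infty)$ into the boxes $[Q^\delta e^{j\Delta},Q^\delta e^{(j+1)\Delta})$, $j\ge0$. By the prime number theorem, the box with left end $z$ contains
\begin{equation}\label{box}
(1+O(\Delta))\,z\int_{\{t:\ Q^t\text{ in the box}\}}\frac{dt}t
\end{equation}
primes.

Let $X=\{t_1,\dots,t_N\}\in\Omega_\delta([0,2])$. Define $\theta(X)$ as the average of $\vartheta(p_1\cdots p_N)$ over all tuples of distinct primes with $p_i$ in the box of $Q^{t_i}$. A subtuple of a uniformly chosen tuple is again uniformly distributed. So $\hat\theta(X)$ is the same average of $\lambda_{p_1\cdots p_N}$.

Since $N\le2/\delta$, we have $p_1\cdots p_N=Q^{T(X)}e^{O(\Delta)}$. Hence $\hat\theta(X)=0$ when $T(X)>1$, and (\ref{dual}) extends $\theta$ to a function of level one on $\Omega_\delta$. If $N\ge3$ and $T(X)\le2-\delta$, all the products $p_1\cdots p_N$ lie in $\mathcal N$. So $\theta$ satisfies (\ref{A1}).

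By construction,
$$\int_{\Omega_\delta^-(W)}\theta\,d\nu=\sum_n\vartheta(n)\pi_n,$$
where $n$ runs over the integers with $\mu(n)=-1$ and no prime factor below $Q^\delta$. By (\ref{box}), $0\le\pi_n\ll1/\varphi(n)$. Unless $\log n$ is within $O(\Delta)$ of $1.01\log Q$ or $1.99\log Q$, we have $\pi_n=(1+O(\Delta))/\varphi(n)$ in the range of (\ref{posit}), and $\pi_n=0$ outside it.

Use $|\vartheta(n)|\le\sum_{d\mid n}|\lambda_d|$ and Lemma \ref{pnt}. The two boundary ranges contribute $O(\Delta)$, and the factors $1+O(\Delta)$ cause an error $O(\Delta\log Q)$. Both are $o(\zeta)$, so (\ref{posit}) implies (\ref{A2}). Thus $\theta$ is $\delta$-admissible, contrary to Theorem \ref{none}. This settles the case $R=2$.

For $R>2$, fix $R-1$ primes in $(D,2D]$. At most one of them divides a given $n\in\mathcal N$. Multiply $n$ by $R-2$ of these primes which do not divide it, and move the weight $a_n$ to the product. The product is squarefree, has at least $R+1$ prime factors, and has the same divisors $d\le D$ as $n$. For large $D$ it is at most $D^{R-\delta/3}$. The theorem follows with $\delta_0=\delta/3$.
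\end{proof}

\bigskip
\noindent\textit{Mathematics Subject Classification}: 11N35, 11N36, 33C45.

\noindent\textit{Key words and phrases}: Weighted sieve. Almost primes. Parity phenomenon. Charlier measure. Christoffel transform. Duality.

\end{document}
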